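\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator*{\av}{av}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{\textbf{Continuous Symmetry Breaking\\via the Peierls Condition}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider classical lattice systems in dimension $d\geq3$ with spins in a
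homogeneous space of a compact Lie group, carrying no invariant vector field.
The interaction is any symmetric, translation-invariant, finite-range
interaction whose constant ground states satisfy a Peierls condition. We prove
that at low temperatures every ergodic Gibbs state breaks the symmetry.

Neither reflection positivity nor any sign condition on the couplings is
needed. The result covers frustrated and many-body $O(N)$ models, nematics and
principal chiral models. The proof is a self-contained block-spin
renormalization.
\end{abstract}

\section{Introduction}

In 1936 Peierls explained why the Ising model orders at low temperatures. In
the hands of Pirogov and Sinai \cite{PS} his argument became a general
principle. Suppose that a finite-range interaction has finitely many periodic
ground states, permuted transitively by its symmetries, and that every local
deviation from them costs energy. Then in dimension $d\geq2$ the symmetry is
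broken at low temperatures. Nothing else about the interaction matters.

The same principle is expected for continuous symmetries in dimension
$d\geq3$. But, as Shlosman and Vignaud stress in their study of interfaces
\cite{SV}, the Pirogov--Sinai theory does not reach such systems, and one is
left with methods that depend on a special structure of the model:

\begin{enumerate}
\item The infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} needs
Reflection Positivity (RP). See \cite{FILS} for its scope, and \cite{Ha} for a
recent extension to Villain-type interactions.

\item Duality and correlation inequalities \cite{FS, KK, DG} need an abelian
group and a particular form of the interaction.

\item The argument of Garban and Spencer \cite{GS} allows non-abelian groups,
but then only in the presence of Nishimori disorder.
\end{enumerate}

\noindent The recent preprints \cite{OAI} on quantum Heisenberg models assume
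ferromagnetic pair couplings. The notable exception to this pattern is the
renormalization group of Balaban, developed in a long series of papers for the
$N$-vector model; see \cite{B1, B2, BO}. For that model it gives much more
than we do here, including the asymptotics of correlations. We are not aware
of a version of it for general groups and interactions.

To see how restrictive the special structures are, take spins
$\sigma_x\in\mathbb{S}^2$ on $\Z^3$ and the Hamiltonian
\begin{equation}
H(\sigma)=-\sum_{x}\sum_{i=1}^3\left(\sigma_x\cdot\sigma_{x+\mathbf e_i}
-\kappa\,\sigma_x\cdot\sigma_{x+3\mathbf e_i}\right).\label{example}
\end{equation}
For small $\kappa>0$ it has the same ground states as the Heisenberg model,
and almost the same spin waves. Yet it is not ferromagnetic, and the RP
criteria of \cite{FILS} do not apply to it.

\textbf{Our main result} is the general principle for continuous symmetries.
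If the constant configurations are ground states, and the energy of any
configuration is locally bounded below by a multiple of its Dirichlet energy,
then in $d\geq3$ all ergodic Gibbs states at low temperature are magnetized.
The group can be any compact Lie group. The interaction can be frustrated and
many-body, and it needs no lattice symmetry other than translations. We make
one assumption on the spin space, (\ref{L}) below, which holds in the usual
examples.

Our method is a block-spin renormalization, in the tradition of
Gaw\c{e}dzki--Kupiainen \cite{GK} and Balaban. The polymer representation, and
the extraction of its quadratic part, follow Brydges and Yau \cite{BY, Br}.
Three choices keep the proof short.

First, the size of the blocks is a small power of the current inverse
temperature, so the scales grow super-exponentially, as they do in KAM theory.
Crude estimates then suffice, and the remainders need only be bounded Borel
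functions.

Second, we never use global coordinates on the configuration space. Given the
block spins, the fine spins are produced by a symmetric, finitely dependent
sampling procedure on the manifold itself. It resembles the block decimation
of Olivieri and Picco \cite{OP}. The symmetry stays exact, so no mass is
generated, and topological defects need no separate treatment.

Third, the energy is localized by a slowly varying partition of unity, as in
the IMS formula for Schr\"odinger operators. This reduces the large-field
problem to one deterministic inequality.

\textbf{Other models.} Besides (\ref{example}) and the non-linear
sigma-models of \cite{SV}, the theorem applies to spins in projective spaces
(nematics), in Grassmannians and flag manifolds, in the group $SU(N)$
(principal chiral models), and to the models of orthonormal frames used for
non-collinear magnets.

The paper is organized as follows. Section 2 states the main result and the
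renormalization theorem behind it. Section 3 constructs one renormalization
step and reduces that theorem to two estimates. These concern large and small
fields, and are proved in Sections 4 and 5. Section 6 deduces the main result.

\section{The Main Result}

Let a compact Lie group $G$ act orthogonally on a Euclidean space
$\mathbb V$. The spin space is the orbit $M=Go$ of a unit vector $o$, with
$\dim M\geq1$ and with its invariant probability measure. (Every homogeneous
space of $G$ can be realized as such an orbit.) Let $G_o$ be the stabilizer of
$o$, and $T\subset\mathbb V$ the tangent space of $M$ at $o$. We assume that
\begin{equation}
\text{no non-zero vector of }T\text{ is fixed by }G_o.\label{L}
\end{equation}
Equivalently, $M$ has no non-zero invariant vector field. This holds for
$\mathbb S^{N-1}$ with $G=O(N)$, $N\geq2$; for the orbits of real symmetric or
Hermitian matrices under conjugation by $O(N)$ or $U(N)$; for $M=SU(N)$ with
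$G=SU(N)\times SU(N)$; and for orthonormal $k$-frames with
$G=O(N)\times\{\pm1\}^k$.

{\small NOTE. Condition (\ref{L}) excludes invariant terms linear in the
gradient, the Lifshitz invariants of the Landau theory. Without it such terms
could be produced by thermal fluctuations, and one would expect spiral rather
than uniform order.}\medskip

For a function $v$ on the lattice we put
$|\nabla v|_x^2=\sum_{x'\sim x}|v_{x'}-v_x|^2$, the sum running over nearest
neighbors, and $\Vert\nabla v\Vert^2=\sum_x|\nabla v|_x^2$. Lattice distances
are taken in the sup-norm, and $\av$ stands for the arithmetic mean.

\begin{definition}[Peierls condition]
A Hamiltonian on $M^{\Z^d}$ satisfies the Peierls condition if it can be
written as $H=\sum_xU_x$, where $U_x$ are the translates of a continuous
$G$-invariant function $U$ of finitely many spins, such that $U$ vanishes on
constant configurations, is of class $C^3$ near them, and for some $c>0$
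\[
U(\sigma)\geq c\,|\nabla\sigma|_0^2\quad\text{for all }\sigma.
\]
\end{definition}

\begin{theorem}
\label{T} Let $d\geq3$ and $0<\theta<1$. Suppose that (\ref{L}) holds and that
$H$ satisfies the Peierls condition. Then the following is true for all large
enough inverse temperatures $\beta$.

\begin{itemize}
\item \textbf{Long-range order.} Every translation-invariant Gibbs state $\mu$
satisfies
\[
\lim_{L\to\infty}\mu\Big(\Big|\av_{x\in[0,L)^d}\sigma_x\Big|^2\Big)
\geq1-\beta^{-\theta}.
\]

\item \textbf{Symmetry breaking.} Every ergodic Gibbs state $\mu$ has
$|\mu(\sigma_0)|^2\geq1-\beta^{-\theta}$. There is a unique point of $M$
nearest to $\mu(\sigma_0)$, and every point of $M$ arises in this way. In
particular, there is a continuum of ergodic Gibbs states, and none of them is
$G$-invariant.
\end{itemize}
\end{theorem}

For pair interactions the hypothesis reduces to the non-degeneracy of the
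spin-wave spectrum, and it survives all small symmetric perturbations:

\begin{corollary}
\label{C} Let $d\geq3$ and let (\ref{L}) hold. Let $J:\Z^d\to\mathbb R$ be even
and finitely supported, with values of any sign, and suppose that
$\hat J(0)-\hat J(k)\geq c|k|^2$ on $[-\pi,\pi]^d$ for some $c>0$. Let $V$ be
any $G$-invariant $C^3$ function of finitely many spins. Then for $|\kappa|$
small enough Theorem \ref{T} applies to
\[
H=-\sum_{x,y}J(x-y)\,\sigma_x\cdot\sigma_y+\kappa\sum_xV_x(\sigma).
\]
\end{corollary}

The main step of the proof is to find a class of weights which is preserved by
a block-spin transformation. The class is indexed by one large number $K$, the
effective inverse temperature. With $[t]_2$ denoting the largest power of $2$
not exceeding $t$, we put
\begin{gather*}
b=[K^{\gamma}]_2,\qquad\ell=[b^{1/(20d)}]_2,\qquad\lambda=b^{2d},\qquad
h=K^{-1/(10d)},\\
\Theta=(\ln K)^{\alpha},\qquad r=[\Theta^4]_2,\qquad\eps=e^{-\sqrt{\ln K}}.
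\end{gather*}
Here $\gamma>0$ is a small constant and $\alpha\geq2$ is a large one. The next
value of $K$ will be
\[
K'=b^{d-2}K,
\]
and a prime always marks an object of the next scale.

A \emph{frame} at a point of $M$ is an element $g\in G$ which takes $o$ to
this point. The \emph{coordinate} of a spin $m\in M$ in this frame is
$Pg^{-1}m$, where $P$ is the orthogonal projection onto $T$. Note that $Po=0$.
A $G_o$-invariant function of the coordinates depends on the frame only
through the point $go$.

\begin{definition}[Admissible forms]
A $G_o$-invariant quadratic form $q$ on the fields $v:\Z^d\to T$ is
$K$-admissible if it depends only on $(v_x-v_0)_{|x|\leq3r}$, and
\[
q(v)\geq\Theta^{-1}\av_{|x|\leq r}|\nabla v|_x^2,\qquad
\sum_xq_x(v)\leq\Theta\Vert\nabla v\Vert^2
\]
for finitely supported $v$, where $q_x$ are the translates of $q$. Its energy
density on $M$-valued configurations is
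\[
e_x(m)=K\left(q_x(v)+|\nabla m|_x^4\right),
\]
where $v$ is the field of coordinates of $m$ in a frame at $m_x$.
\end{definition}

Let $\mathbb T$ be a discrete torus whose side is a multiple of $\ell^2$. We
split it into cubes of side $\ell$, called \emph{cells}. For a set $X$ of
cells, $|X|$ is their number, and $X^i$ is the set of cells within distance $i$
of $X$ in the lattice of cells. Two cells are \emph{linked} if their distance
is at most $10$; connected sets and components are understood in this sense.
We use the partition of unity and the local energies
\[
\chi_B(x)=\av_{|x'-x|\leq\ell/4}\mathbb I_{x'\in B},\qquad
E_B=\sum_x\chi_B(x)e_x,\qquad E_X=\sum_{B\in X}E_B.
\]

\begin{definition}[Regular weights]
A function $W$ on $M^{\mathbb T}$ is $K$-regular if
\begin{equation}
W(m)=\mathrm{const}\cdot e^{-\sum_xe_x(m)}\sum_X\rho(X,m),\label{rep}
\end{equation}
where the constant is positive, $e_x$ is the energy density of a
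$K$-admissible form, $X$ runs over all sets of cells, and the activities
$\rho$ have the following properties:

\begin{enumerate}
\item $\rho(X,\cdot)$ is a real $G$-invariant Borel function of the spins in
$X^5$, and $\rho$ is covariant under translations by $\ell\Z^d$;

\item $\rho(\emptyset)=1$, and $\rho(X)$ is the product of the activities of
the components of $X$;

\item for connected $X\neq\emptyset$,
\begin{equation}
|\rho(X)|\leq h^{|X|+1}R(X)\prod_{B\in X}(1+E_{B^5})^{3/2},\label{bound}
\end{equation}
where $R(X)=\prod_{B\in X^5}\left(1+e^{-\lambda+(1-\eps)E_B}\right)$.
\end{enumerate}
\end{definition}

The factor $R$ allows an activity to cancel almost all of the energy of a
cell, but only at the price $e^{-\lambda}$.

The \emph{blocks} are the cubes $[y]=by+\{0,\ldots,b-1\}^d$, and their labels
$y$ are the \emph{coarse sites}. Let $\bar m_y\in\mathbb V$ be the mean of $m$
over $[y]$. If $\bar m_y$ lies in a fixed small tubular neighborhood of $M$,
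let $\hat m_y$ be its nearest point in $M$; otherwise put $\hat m_y=m_{by}$. In
both cases, by the Poincar\'e inequality,
\begin{equation}
|\hat m_y-\bar m_y|^2\leq C\av_{x\in[y]}|m_x-\bar m_y|^2
\leq Cb^{2-d}\sum_{x\in[y]}|\nabla m|_x^2.\label{poinc}
\end{equation}
The block spins $m'_y\in M$ are drawn with the probability density
\[
\mathcal T(m'|m)=\mathrm{const}\cdot\prod_ye^{-K'|m'_y-\hat m_y|^2}.
\]
By homogeneity the constant does not depend on $m$.

\begin{theorem}[Renormalization]
\label{RG} Let $d\geq3$ and let (\ref{L}) hold. Fix $\gamma$ small enough, and
then $\alpha$ large enough. Let $K$ be large enough, and let the side of
$\mathbb T$ be a multiple of $b(\ell')^2$. If $W$ is $K$-regular, then
\[
W'(m')=\int W(m)\,\mathcal T(m'|m)\,dm
\]
is $K'$-regular.
\end{theorem}

\section{Proof of Theorem \ref{RG}}

\subsection{Conventions}

Constants $C$ depend only on $d$, $G$ and $M$. We write $s\lesssim t$ if
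$s\leq(\ln K)^{C'}t$, where $C'$ may depend on $\gamma$ and $\alpha$ as well.
The symbol $O^*(t)$ denotes a quantity of size at most $b^Ct$. A quantity is
\emph{negligible} if it tends to zero faster than any power of $K$. For
$\gamma$ small and $\alpha$, $K$ large we have
\begin{gather*}
\Theta'\geq C\Theta,\qquad2r\leq r'\lesssim1,\qquad\ell\leq\ell'\leq\ell^2,
\qquad\lambda\leq\lambda'\leq\lambda\ell^{1/8},\\
b^C\leq h^{-1/200},\qquad h'\geq hb^{-1/10},
\end{gather*}
for each of the finitely many constants $C$ met below. Also
$1/\eps=K^{o(1)}$, while $\eps/\eps'$ exceeds every power of $\ln K$. We put
\[
p=\lambda'\ell^{1/4}.
\]

From now on the letter $a$ denotes an old cell and $B$ a new one. Thus $B$ is
a cube of coarse sites of side $\ell'$, and we identify it with the union of
its blocks. Every old cell lies in one block. We write $z\approx y$ if
$|z-y|\leq Cr'$, with a constant which may change from line to line, and $1_y$
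for the restriction to $[y]$. Note that $r'\ll\ell'$.

Apply the upper bound on $q$ to the function $v-v_0$, cut off outside the
range of $q$, and use $|(1-P)(m-o)|\leq C|m-o|^2$ for $m\in M$. This gives,
for all configurations,
\begin{equation}
K|\nabla m|_x^2\lesssim e_x(m)\lesssim K\sum_{|x'-x|\leq3r}|\nabla m|_{x'}^2.
\label{ex}
\end{equation}

\subsection{The Gaussian problem}

Here we work on the infinite lattice. The operators we construct are periodic
and of finite range, so they also act on the torus. For $T$-valued fields $v$
on the sites and $w$ on the coarse sites put
\[
f_y(v,w)=\av_{|z-y|\leq2r'}\Big(\sum_{x\in[z]}q_x(v)
+b^{d-2}|w_z-\bar v_z|^2\Big).
\]
We use the same letter for the associated bilinear form. The Poincar\'e
inequality on pairs of adjacent blocks gives
\begin{equation}
C\Theta f_y(v,w)\geq\av_{|z-y|\leq r'}\Big(b^{d-2}|\nabla w|_z^2
+\sum_{x\in[z]}\big(|\nabla v|_x^2+b^{-2}|v_x-w_z|^2\big)\Big).\label{coer}
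\end{equation}
Write $\sum_xq_x(v)=\langle v,\sQ v\rangle$ and
$\sum_yf_y(v,0)=\langle v,\sH v\rangle$. Then $\sH=\sQ+b^{-2}\Pi$, where $\Pi$
is the projection onto the fields constant on blocks, and
\begin{equation}
(C\Theta)^{-1}(-\Delta+b^{-2})\leq\sH\leq C\Theta(-\Delta+b^{-2}).\label{H}
\end{equation}

We group the blocks into \emph{boxes} $\square$ of side $r$ blocks, and give
the boxes $2^d$ colors, numbered in some order, according to the parities of
their coordinates. Every new cell is a union of boxes.

\begin{lemma}
\label{gauss} There are $G_o$-equivariant linear operators $I$, $\sS$, $\sM$
of norm $O^*(1)$ with the following properties.

\begin{enumerate}
\item $I$ maps coarse fields to fine ones, preserves constants and commutes
with coarse translations. On $[y]$ the field $Iw$ depends only on
$(w_z)_{|z-y|\leq r}$. Moreover
\begin{gather}
\sum_yf_y(Iw,w)\leq C\Theta b^{d-2}\Vert\nabla w\Vert^2,\label{I1}\\
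f_y(Iw,w)+b^2\max_{x\in[y]}|\nabla Iw|_x^2\lesssim
b^{d-2}\sum_{z\approx y}|\nabla w|_z^2,\label{I2}
\end{gather}
and $\sum_yf_y\big((Iw,w),(\zeta,0)\big)$ is a negligible multiple of
$\Vert\nabla w\Vert\,\Vert\zeta\Vert$.

\item $\sS$ is positive, acts within each box, and
$b^{-2}\lesssim\sS^2\lesssim1$. The operator $\sM$ has range $rb$, and
$\sM\zeta$ on a box depends only on $\zeta$ in boxes of smaller colors. Both
are $2rb$-periodic. For $\sA=\sS(1-\sM)$ the norm of $\sA^*\sA-\sH$ is
negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a Combes--Thomas bound \cite{CT}. The symbol of $\sQ$ satisfies
$0\leq\hat\sQ(k)\leq C\Theta|k|^2$. So it vanishes at $k=0$ together with its
gradient, and its second derivatives there are at most $C\Theta$. Its third
derivatives are $\lesssim1$ for $|\mathrm{Im}\,k|\leq1/r$. Hence for real
$k,\xi$ with $|\xi|\leq\Theta^{-3}b^{-1}$,
\begin{align*}
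\Vert\hat\sQ(k+i\xi)-\hat\sQ(k)\Vert
&\leq C\Theta|\xi|(|k|+|\xi|)+(\ln K)^{C'}|\xi|(|k|+|\xi|)^2\\
&\leq C\Theta^{-2}(|k|^2+b^{-2}).
\end{align*}
Conjugation by $e^{\xi\cdot x}$ changes $\Pi$ by at most $C\Theta^{-3}$. By
(\ref{H}), the real part of the conjugated $\sH$ is therefore at least
$(C\Theta b^2)^{-1}$. The same holds for the compression $\sH_\Lambda$ of $\sH$
to any set $\Lambda$ of sites, so
\begin{equation}
|\sH_\Lambda^{-1}(x,x')|\leq C\Theta b^2\exp\big(-|x-x'|/(\Theta^3b)\big).
\label{CT}
\end{equation}
The sum of the right side over $|x-x'|\geq rb/2$ is negligible.

1. Let $\tilde w$ equal $w_y$ on $[y]$. For finitely supported $w$, the
minimizer of $\sum_yf_y(\cdot,w)$ is $v=I_\infty w=b^{-2}\sH^{-1}\tilde w$. The
kernel $I_\infty$ preserves constants. Comparison with the multilinear
interpolation of $w$ gives (\ref{I1}) for $I_\infty$. Since
$\sQ v=b^{-2}(\tilde w-\Pi v)$, we have
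$\Vert\sQ v\Vert^2\leq b^{-2}\sum_yf_y(v,w)$. The function $|k|^{-2}$ is
integrable for $d\geq3$, so the Fourier transform gives
\[
\sup_x|\nabla v|_x^2\leq C\Vert\Delta v\Vert^2\leq C\Theta^2\Vert\sQ v\Vert^2
\lesssim b^{d-4}\Vert\nabla w\Vert^2.
\]
For $x\in[y]$ put
$(Iw)_x=w_y+\sum_{|z-y|\leq r}I_\infty(x,z)(w_z-w_y)$. By (\ref{CT}),
$\Vert(I-I_\infty)w\Vert$ is a negligible multiple of $\Vert\nabla w\Vert$. So
$I$ obeys the same bounds, and it solves the Euler--Lagrange equation up to a
negligible error. To get (\ref{I2}), apply these bounds to
$(w_z-w_y)\mathbb I_{z\approx y}$.

2. Let $\mathsf P_i$ be the restriction to the color $i$, let $\Lambda_i$ be
the union of the boxes of colors $\geq i$, and let
$\mathsf C_i=\sH_{\Lambda_i}^{-1}$, extended by zero. Minimizing over one color
at a time, we get
\[
\langle\zeta,\sH\zeta\rangle=\sum_i\big\langle\xi_i,
(\mathsf P_i\mathsf C_i\mathsf P_i)^{-1}\xi_i\big\rangle,\qquad
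\xi_i=\mathsf P_i\zeta+\mathsf P_i\mathsf C_i\sH\sum_{j<i}\mathsf P_j\zeta.
\]
Let $\sM$ be the operator $-\sum_{j<i}\mathsf P_i\mathsf C_i\sH\mathsf P_j$,
summed over $i$ and $j$, with its kernel cut off at the distance $rb$. On the
color $i$ let $\sS^{-2}$ be the box-diagonal part of
$\mathsf P_i\mathsf C_i\mathsf P_i$. Distinct boxes of one color are more than
$rb$ apart, so by (\ref{CT}) both truncations are negligible. The bounds on
$\sS$ follow from (\ref{H}).
\end{proof}

Since $\sM^{2^d}=0$, the inverse $\sA^{-1}$ has range at most $Crb$. Therefore
\begin{equation}
f_y(\zeta,0)\lesssim\sum_{z\approx y}|1_z\sA\zeta|^2,\qquad
|1_y\sA\zeta|^2\lesssim\sum_{z\approx y}f_z(\zeta,0).\label{local}
\end{equation}
For the first bound, cut $\sA\zeta$ off outside $\{z\approx y\}$. For the
second, multiply $\zeta$ by a cutoff with gradient at most $1/b$, and use
(\ref{H}) and (\ref{coer}).

The total energy of $(v,w)$ is, almost exactly, the energy of $(Iw,w)$ plus
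$\Vert\sA\zeta\Vert^2$, where $\zeta=v-Iw$. Locally this is true only up to a
flux, which we define by
\[
t_{yz}=f_y\big((2Iw+\zeta,2w),(\sA^{-1}1_z\sA\zeta,0)\big).
\]
It vanishes unless $z\approx y$. Put
$S_y=\sum_{z\approx y}\big(|1_z\sA\zeta|^2+b^{d-2}|\nabla w|_z^2\big)$. Lemma
\ref{gauss}, the bound (\ref{local}) and the Cauchy--Schwarz inequality give
$|t_{yz}|\lesssim S_y$ and
\begin{equation}
\sum_zt_{yz}=f_y(v,w)-f_y(Iw,w),\qquad
\sum_yt_{yz}=|1_z\sA\zeta|^2+(\text{negligible})\,S_z.\label{flux}
\end{equation}

Finally we put $q^0(w)=b^{2-d}f_0(Iw,w)$. By (\ref{coer}) and (\ref{I1}) this
form is $K'$-admissible, even with $C\Theta$ in place of $\Theta'$. We denote
its energy density at the scale $K'$ by $e^0_y(m')$.

\subsection{Sampling the fine spins}

The non-linear counterpart of $Kf_y$ is
\[
F_y(m,m')=\av_{|z-y|\leq2r'}\Big(\sum_{x\in[z]}e_x(m)
+K'|m'_z-\hat m_z|^2\Big).
\]
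By (\ref{poinc}) and (\ref{ex}), for all configurations
\begin{equation}
F_y\gtrsim K'|\nabla m'|_y^2+Kb^{-2}\sum_{x\in[y]}|m_x-m'_y|^2.\label{F}
\end{equation}

Let $\phi:T\to M$ be the inverse of $P$ near $o$ on a small ball around $0$,
and put $\phi=o$ outside this ball. Given a box $\square$, take a frame $g$ at
the block spin of its first block. Let $v,w$ be the coordinates of $m,m'$ in
this frame, and define on $\square$
\[
\hat v=Iw+\sM(v-Iw),\qquad\eta=\sqrt K\,\sS\big(g^{-1}m-\phi(\hat v)\big),
\]
where $\sS$ acts as the identity in the directions normal to $T$. The
predicted value $\hat v$ depends on $m$ only in boxes of smaller colors. We put
\[
\nu_y=|1_y\eta|^2\quad(y\in\square),\qquad
N_\square=\int\exp\Big(-\sum_{y\in\square}\nu_y\Big)\,dm_\square.
\]
These functions are $G$-invariant and independent of the choice of $g$.
Restricting each spin to the ball of radius $1/K$ around its predicted value,
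we see that $K^{-C(rb)^d}\leq N_\square\leq1$.

For fixed $m'$ let $\E$ be the expectation with respect to the probability
measure
\[
\prod_\square N_\square^{-1}\,e^{-\sum_y\nu_y}\,dm.
\]
It samples the boxes color by color. So the spins of $[y]$ are functions of
$(m'_z)_{z\approx y}$ and of independent random variables attached to the boxes
within distance $Cr'$. A new cell has at most $b^{d+1/10}$ sites. Integrating
in the decreasing order of colors, we get for every set $\Omega$ of new cells
\begin{equation}
\E\exp\Big(\sum_{y\in\Omega}\nu_y\Big)\leq\exp\big(b^{d+1}|\Omega|\big).
\label{crude}
\end{equation}

\begin{definition}[Bad and calm cells]
Put $n_y=\nu_y+K'|\nabla m'|_y^2$. A new cell $B$ is bad if
$\sum_{y\in B}n_y>p$. It is calm if no cell of $B^1$ is bad.
\end{definition}

We call $(m,m')$ \emph{flat} in a region if all the spins of both fields there
lie within $O^*(K^{-1/2})$ of one point. Let $\tau_{yz}$ be the value of
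$Kt_{yz}$ on the coordinates of $(m,m')$ in a frame at $m'_y$.

\begin{lemma}
\label{flat}\mbox{}

\begin{enumerate}
\item Let $(m,m')$ be flat in $\{z\approx y\}$, let $v,w$ be its coordinates
in a frame at any point within $O^*(K^{-1/2})$ of these spins, and let
$\zeta=v-Iw$. Then, up to errors $O^*(K^{-1/2})$, for $x\in[y]$ and
$\square\ni y$,
\begin{gather*}
e_x=Kq_x(v),\qquad F_y=Kf_y(v,w),\qquad e_y^0=Kf_y(Iw,w),\\
\nu_y=K|1_y\sA\zeta|^2,\qquad\tau_{yz}=Kt_{yz},\qquad
\ln N_\square=\ln N^0_\square,
\end{gather*}
where the constant $N_\square^0$ depends only on the color of $\square$.

\item If $B$ is calm, then $(m,m')$ is flat within distance $\ell'/2$ of $B$.

\item For all configurations,
$\min(n_y,p)\lesssim\sum_{z\approx y}F_z+K^{-1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Frames at two points at distance $\delta$ can be chosen $C\delta$-close.
For spins within $\delta$ of these points, the two coordinates then differ by
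a common constant plus $O(\delta^2)$. The quadratic forms on the right sides
are $G_o$-invariant, and do not change when one constant is added to both $v$
and $w$. The normal components of differences of spins are $O(\delta^2)$, and
the coordinate of $\hat m_z$ is $\bar v_z+O(\delta^2)$. So the first five
errors are $O^*(K\delta^3)$, with $\delta=O^*(K^{-1/2})$.

The integrand of $N_\square$ is at most
$\exp(-Kb^{-3}\Vert g^{-1}m-\phi(\hat v)\Vert^2)$. In view of the lower bound
on $N_\square$, non-flat configurations make a negligible relative
contribution. On the flat ones we use the formula for $\nu$, and the fact that
the density of $dm_x$ in coordinates is $\mathrm{const}\,(1+O(\delta^2))$. What
remains is a Gaussian integral $N^0_\square$, independent of $\hat v$.

2. The field $m'$ varies by $O^*(K^{-1/2})$ on $B^1$. Suppose that the claim
holds for the spins on which $\hat v$ depends in a given box. Then
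$\hat v=O^*(K^{-1/2})$, and the bound $\nu_y\leq p$ gives the claim in this
box. Induction over the $2^d$ colors loses a margin of $Cr<\ell'/2$.

3. We may assume that $\sum_{z\approx y}F_z\leq p$. Then the configuration is
flat around $y$ by (\ref{F}). Use part 1, the second bound of (\ref{local}),
the inequality $f_z(\zeta,0)\leq2f_z(v,w)+2f_z(Iw,w)$, and then (\ref{I2}) and
(\ref{coer}).
\end{proof}

\subsection{Localization of the energy}

For new cells $B,\tilde B$ put
\[
J_{B\tilde B}=\mathbb I_{B\text{ or }\tilde B\text{ is calm}}\,
\sum_{y,z}\big(\chi_B(y)\chi_{\tilde B}(z)-\chi_{\tilde B}(y)\chi_B(z)\big)
\tau_{yz}.
\]
This is antisymmetric, and it vanishes unless $\tilde B\in B^1$. Define
\[
u_B^0=\sum_y\chi_B(y)\big(e_y^0+\nu_y-F_y\big)+\sum_{\tilde B}J_{B\tilde B}
+\sum_{\square\subset B}\ln\frac{N_\square}{N^0_\square}.
\]
The function $u^0_B$ is $G$-invariant and depends only on the spins in $B^3$.
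The fluxes cancel in the sum over $B$, and we get the exact identity
\begin{equation}
W'(m')=\mathrm{const}\cdot e^{-\sum_ye_y^0(m')}\;
\E\Big[\prod_Be^{u_B^0}\sum_X\rho(X,m)\Big].\label{exact}
\end{equation}

\begin{lemma}
\label{u0} If $B$ is calm, then $u_B^0=O^*(K^{-1/2})$. For every $B$,
\[
u_B^0\leq\sum_y\chi_B(y)\big(e_y^0+\nu_y-F_y\big)+p\ell^{-2/3}.
\]
\end{lemma}

\begin{proof}
For calm $B$ we have
$\sum_{\tilde B}J_{B\tilde B}=\sum_{y,z}(\chi_B(y)-\chi_B(z))\tau_{yz}$, and the
first claim follows from (\ref{flux}) and Lemma \ref{flat}. In a non-zero
$J_{B\tilde B}$ all the sites involved are within $\ell'/3$ of a calm cell, so
the sum of the corresponding $|\tau_{yz}|$ is $\lesssim p$. The coefficients
are at most $C|y-z|/\ell'$, whence $|J_{B\tilde B}|\lesssim p/\ell'$. The last
sum in $u^0_B$ is at most $b^{d+1}$.
\end{proof}

\subsection{The new form}

Only the activities of single cells need renormalization. For an old cell $a$
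let $\rho_0(a)$ be the value $\rho(\{a\})$, clipped to the interval with
endpoints $\pm h^2(1+E_{a^5})^{3/2}$. It is a $G$-invariant function of the
spins in $a^6$. For $v:a^6\to T$ put
\[
\psi_a(v)=\mathbf E\,\rho_0\big(a,\phi(v+\zeta)\big),
\]
where $\zeta$ is the centered Gaussian field with covariance $(2K\sH)^{-1}$,
restricted to $a^6$. The function $\psi_a$ is smooth. Let $\psi_a^{(2)}$ be the
quadratic term of its Taylor expansion at $0$.

\begin{lemma}
\label{taylor} We have $|\psi_a(0)|\leq h^2\ell^{2d}$,
$|\psi_a^{(2)}(v)|\leq h^2\ell^{2d}K\Vert v\Vert^2$, and for all $v$
\[
|\psi_a(v)-\psi_a(0)-\psi_a^{(2)}(v)|\leq
h^2\ell^{2d}\big(K\Vert v\Vert^2\big)^{3/2}.
\]
\end{lemma}

\begin{proof}
By (\ref{ex}), $|\rho_0(a,\phi(v))|\lesssim h^2(1+K\Vert v\Vert^2)^{3/2}$. By
(\ref{H}) and $d\geq3$, each $\zeta_x$ has variance $\lesssim1/K$, while the
covariance matrix of $\zeta$ is $\gtrsim1/K$. Differentiating the Gaussian
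density and applying the Cauchy--Schwarz inequality, we get for $0\leq j\leq3$
\[
\Big|\frac{d^j}{dt^j}\psi_a(tv)\Big|\lesssim
h^2\big(\ell^d+t^2K\Vert v\Vert^2\big)^{3/2}\big(K\Vert v\Vert^2\big)^{j/2}.
\]
The linear term of $\psi_a$ is $G_o$-invariant, so it vanishes by (\ref{L}).
For $K\Vert v\Vert^2\leq1$ we use Taylor's formula. Otherwise we bound the
three terms separately.
\end{proof}

Let $x_a$ be the first site of $a$, and let $v^a(w)$ be the restriction of
$Iw-(Iw)_{x_a}$ to $a^6$. Put
\[
c_0=\sum_{a\subset[y]}\psi_a(0),\qquad
\delta q_y(w)=-\frac1{K'}\sum_{a\subset[y]}\psi_a^{(2)}\big(v^a(w)\big),\qquad
q'=q^0+\delta q_0.
\]
Since $\rho$, $\sH$ and $I$ are $b$-periodic, $c_0$ does not depend on $y$, and
the $\delta q_y$ are translates of one $G_o$-invariant form. This form depends
only on differences, and
$|\delta q_y(w)|\leq O^*(h^2)\sum_{|z-y|\leq r'}|\nabla w|_z^2$. Hence $q'$ is
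$K'$-admissible. Its energy density is $e'_y=e_y^0+\delta e_y$, where
\begin{equation}
|\delta e_y|\leq O^*(h^2)\,K'\sum_{|z-y|\leq r'}|\nabla m'|_z^2.\label{de}
\end{equation}
We define
\[
u_B=u_B^0+\sum_{y\in B}(\delta e_y-c_0).
\]
The identity (\ref{exact}) remains true with $e'_y,u_B$ in place of
$e^0_y,u_B^0$. For calm $B$ we have $u_B=O^*(h^2)$.

\subsection{The new activities}

Let $X$ be a connected set of old cells. If $|X|\leq2^{d+2}$, let $\bar X$
consist of the single new cell which contains the lexicographically first cell
of $X$. Otherwise let $\bar X$ be the set of all new cells meeting $X$. In the
latter case a walk around a spanning tree of $X$ shows that
$|\bar X|\leq2^d(1+C|X|/b)\leq|X|/2$. For a general $X$ with components $X_i$
put $\bar X=\bigcup_i\bar X_i$. Note that $X$ lies inside $\bar X^1$.

A \emph{pair over} a set $X'$ of new cells is a set $X$ of old cells together
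with a set $Y$ of new cells, such that $Y\cap\bar X^1=\emptyset$ and
$\bar X\cup Y=X'$. We put
\[
\Phi_{X,Y}=\rho(X)\prod_{B\in\bar X^1}e^{u_B}\prod_{B\in Y}(e^{u_B}-1),\qquad
\rho'(X')=\sum_{(X,Y)\text{ over }X'}\E\,\Phi_{X,Y}.
\]
Writing $e^{u_B}=1+(e^{u_B}-1)$ for $B\notin\bar X^1$, we obtain the
representation (\ref{rep}) for $W'$.

The function $\Phi_{X,Y}$ depends only on the spins in $(X')^4$, so
$\rho'(X')$ depends only on $m'$ in $(X')^5$. It is $G$-invariant and covariant
by construction. A pair over $X'$ is the same thing as a collection of pairs
over the components of $X'$. The function $\Phi$ factorizes accordingly, and
its factors are independent under $\E$. So $\rho'$ factorizes, and only the
bound (\ref{bound}) remains to be proved.

The \emph{degree} of a pair is $\deg(X,Y)=\sum_i(|X_i|+1)+2|Y|$.

\begin{proposition}
\label{large} For every pair over $X'$,
\[
\E|\Phi_{X,Y}|\leq(b^Ch)^{\deg(X,Y)}\big(1+e^{-\lambda'/2}R'(X')\big).
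\]
\end{proposition}

The pairs of degree $2$ lie over single cells $B$. They are
$(\emptyset,\{B\})$ and $(\{a\},\emptyset)$ with $a\subset B$. Let $\rho_1(B)$
be their total contribution.

\begin{proposition}
\label{small} We have
$|\rho_1(B)|\leq\frac12(h')^2R'(B)\,(1+E'_{B^5})^{3/2}$.
\end{proposition}

Let us finish the proof, assuming these two estimates. Always
$\deg\geq2|X'|$, so a pair of degree at least $3$ has
$\deg\geq\frac43(|X'|+1)$. Since $R'\geq1$, Proposition \ref{large} bounds its
contribution by
\[
h^{0.99\deg}R'(X')\leq h^{1.2(|X'|+1)}\,h^{0.09(|X|+|Y|)}R'(X').
\]
At most $b^{d+2}|X'|$ cells, old or new, can belong to $X$ or $Y$. So the sum
of $h^{0.09(|X|+|Y|)}$ over all pairs is at most
$(1+h^{0.09})^{b^{d+2}|X'|}\leq2^{|X'|}$. The pairs of degree at least $3$ thus
contribute at most $\frac12(h')^{|X'|+1}R'(X')$. Together with Proposition
\ref{small} this gives (\ref{bound}) at the new scale. $\blacksquare$

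\section{Estimates for large fields}

We fix a pair $(X,Y)$ over $X'$. For $\cN\subset\bar X^1\cup Y$ let
$\mathbb I_\cN$ be the indicator of the event that $\cN$ is exactly the set of
non-calm cells of $\bar X^1\cup Y$.

\subsection{The stability bound}

When we expand the factor $R(X)$, most of the energy is cancelled on some set
$D$ of old cells. In a calm region this hardly affects the energy of the block
spins, because an old cell is much smaller than a block. Elsewhere we keep
only the fraction $\eps$ of the energy, and this is enough to pay for all the
errors.

\begin{lemma}
\label{stab} Let $D\subset X^5$ and $\cN\cap\bar X^1\subset Z\subset\cN$. Then
\[
\E\Big[\mathbb I_\cN\exp\Big(\sum_{B\in Z}u_B+(1-\eps)E_D\Big)\Big]
\leq\exp\Big(\frac\lambda2|D|-3\lambda'|\cN^2|+(1-\eps')E'_{\cN^2}\Big).
\]
\end{lemma}

\begin{proof}
We distribute $(1-\eps)E_D$ among the new cells, as the sum of the terms
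\[
L_B=(1-\eps)\sum_y\chi_B(y)\av_{|z-y|\leq2r'}\sum_{x\in[z]}\sum_{a\in D}
\chi_a(x)e_x\leq(1-\eps)\sum_y\chi_B(y)F_y.
\]
Let $D_B$ be the set of those $a\in D$ which enter $L_B$ with a non-zero
coefficient. It is empty unless $B\in\bar X^1$, and $\sum_B|D_B|\leq C|D|$. Let
$Z_0$ be the set of $B\notin\cN$ with $D_B\neq\emptyset$. Then $L_B=0$ outside
$Z\cup Z_0$. We work on the event $\mathbb I_\cN=1$.

\emph{Calm cells.} Let $B\in Z_0$, and use the coordinates of Lemma
\ref{flat}. Up to $O^*(K^{-1/2})$ we have $L_B=\omega(Iw+\zeta)$, where
$\omega$ is a non-negative quadratic form with
$\omega(\zeta)\leq K\sum_y\chi_B(y)f_y(\zeta,0)$. Apply (\ref{flux}) to the
pair of fields $(\zeta,0)$. As in Lemma \ref{u0}, this gives
\[
\omega(\zeta)\leq\sum_y\chi_B(y)\nu_y+p\ell^{-2/3}\leq Cp.
\]
By (\ref{I2}), $\omega(Iw)\lesssim|D_B|\,\ell^db^{-2}p$. The Cauchy--Schwarz
inequality for $\omega$ now gives
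\begin{equation}
L_B\leq\sum_y\chi_B(y)\nu_y+p\ell^{-1/2}|D_B|.\label{calmL}
\end{equation}

\emph{Other cells.} Put $\chi=\sum_{B\in Z}\chi_B$ and
$\cD=K'\sum_{y\in\cN^1}|\nabla m'|_y^2$. By Lemma \ref{u0} and (\ref{de}),
\begin{equation}
\sum_{B\in Z}(u_B+L_B)\leq E'_Z+h\cD+\sum_y\chi(y)(\nu_y-\eps F_y)
+p\ell^{-1/2}|\cN|.\label{badL}
\end{equation}
Let $\Omega=(\cN\cup Z_0)^1$, and let $\mathcal B$ be the union of the bad
cells of $\cN^1$. There are at least $3^{-d}|\cN|$ of them, and $\chi_B$
vanishes on $\mathcal B$ for every calm $B$. Adding (\ref{calmL}) and
(\ref{badL}), we get
\begin{equation}
\begin{split}
\sum_{B\in Z}u_B+(1-\eps)E_D\leq{}&\sum_{y\in\Omega}\nu_y+E'_Z
+\tfrac12E'_{\cN^2\setminus Z}+h\cD-\Gamma\\
&+Cp\ell^{-1/2}(|\cN|+|D|),
\end{split}\label{sum}
\end{equation}
where the gain is
\[
\Gamma=\eps\sum_y\chi(y)F_y+\sum_{y\in\mathcal B}(1-\chi(y))\nu_y
+\tfrac12E'_{\cN^2\setminus Z}.
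\]

\emph{The gain.} We claim that
\begin{equation}
\Gamma\gtrsim\eps\,(\cD+p|\cN|).\label{gain}
\end{equation}
On $\cN^1$ we have $\sum_{B\in\cN^2\setminus Z}\chi_B=1-\chi$. Both $F_y$ and
$e'_y$ are $\gtrsim K'|\nabla m'|_y^2$, so $\Gamma\gtrsim\eps\cD$. Next,
\[
3^{-d}p|\cN|\leq\sum_{y\in\mathcal B}\min(n_y,p).
\]
The sites with $\chi(y)\leq\frac12$ contribute at most $2\Gamma+\cD$ to this
sum. If $\chi(y)>\frac12$, then $\chi(z)\geq\frac14$ for all $z\approx y$. By
part 3 of Lemma \ref{flat}, such sites contribute
$\lesssim\sum_z\chi(z)F_z+|\cN|$. This proves (\ref{gain}).

By (\ref{ex}), $E'_Z\lesssim\cD$. Both $\eps/\eps'$ and $\eps/h$ exceed every
power of $\ln K$, so $\eps'E'_Z+h\cD\leq\Gamma/2$. Since
$p=\lambda'\ell^{1/4}$, we also have $\Gamma/2\geq4\lambda'|\cN^2|$. Finally
$p\ell^{-1/2}\leq\lambda\ell^{-1/8}$. Thus the right side of (\ref{sum}) is at
most
\[
\sum_{y\in\Omega}\nu_y+(1-\eps')E'_{\cN^2}-4\lambda'|\cN^2|
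+C\lambda\ell^{-1/8}(|\cN|+|D|).
\]
It remains to apply (\ref{crude}), with $|\Omega|\leq C(|\cN|+|D|)$ and
$b^{d+1}\ll\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{large}}

The sets $X_i^5$ are disjoint, so
\[
\prod_iR(X_i)=\sum_{D\subset X^5}e^{-\lambda|D|+(1-\eps)E_D}.
\]
If $a\in X$ lies in a calm cell, then $(1+E_{a^5})^{3/2}=O^*(1)$ by flatness.
In any case this factor is at most $K^4$. For calm $B$ we use $e^{u_B}\leq2$
and $|e^{u_B}-1|=O^*(h^2)$. For non-calm $B\in Y$ we use
$|e^{u_B}-1|\leq1+e^{u_B}$. Since $h^{-2}K^{4(b\ell')^d}\leq e^{\lambda'/2}$,
we obtain
\[
|\Phi_{X,Y}|\leq(b^Ch)^{\deg}\sum_{\cN,D,Z}e^{\lambda'|\cN|/2-\lambda|D|}\,
\mathbb I_\cN\exp\Big(\sum_{B\in Z}u_B+(1-\eps)E_D\Big),
\]
with $Z$ as in Lemma \ref{stab}. By that lemma, the terms with given $\cN$ and
$D$ have total expectation at most
\begin{equation}
(b^Ch)^{\deg}\,e^{-\lambda|D|/2}
\exp\big(-2\lambda'|\cN^2|+(1-\eps')E'_{\cN^2}\big).\label{ND}
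\end{equation}
The sum of $e^{-\lambda|D|/2}$ over $D$ is at most $2^{|X|}$, which is absorbed
in the first factor. We have $\cN^2\subset(X')^5$, and at most $2^{|\cN^2|}$
sets $\cN$ have the same $\cN^2$. So the sum of the last factor over
$\cN\neq\emptyset$ is at most $e^{-\lambda'/2}R'(X')$. $\blacksquare$

\section{Estimates for small fields}

In this section we prove Proposition \ref{small}. If some cell of $B^5$ has
energy above $3\lambda'$, then $R'(B)\geq e^{\lambda'}$, and the claim follows
from Proposition \ref{large}. So we assume that
\[
E'_{B^5}\leq C\lambda'.
\]
Then $K'\sum_{y\in B^5}|\nabla m'|_y^2\leq p/2$. In particular, $m'$ varies by
$O^*(K^{-1/2})$ on $B^5$.

\subsection{Reduction to a Gaussian integral}

Let $\mathcal A$ be the event that no cell of $B^2$ is bad. By (\ref{crude}),
its complement has probability at most $e^{-p/4}$. By (\ref{ND}), the terms
with $\cN\neq\emptyset$ or $D\neq\emptyset$ contribute a negligible multiple of
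$R'(B)$. The difference $|\rho(\{a\})-\rho_0(a)|$ is bounded by the terms with
$D\neq\emptyset$. On $\mathcal A$ the functions $\rho_0(a)$ and $u_{\tilde B}$,
$\tilde B\in B^1$, are $O^*(h^2)$. Hence
\begin{equation}
\rho_1(B)=\E\Big[\mathbb I_{\mathcal A}\Big(u_B+\sum_{a\subset B}\rho_0(a)
\Big)\Big]+O^*(h^4)R'(B).\label{first}
\end{equation}

Fix a frame $g$ at one of the block spins of $B$. Let $w$ be the coordinates
of $m'$ in it, and write $v^a=v^a(w)$. By Lemma \ref{u0}, and the change of
frames described in the proof of Lemma \ref{flat}, on $\mathcal A$ we have
\begin{equation}
u_B=-\sum_{a\subset B}\big(\psi_a(0)+\psi_a^{(2)}(v^a)\big)+O^*(K^{-1/2}).
\label{counter}
\end{equation}

Now fix $a\subset B$ and pass to a nearby frame at the point
$g\phi((Iw)_{x_a})$. The coordinates $w^a$ of $m'$ in this frame satisfy
$Iw^a=v^a+O^*(K^{-1})$ on $a^6$. This change of frame is free, because
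$\rho_0(a)$ is $G$-invariant; this is why no mass term appears.

Consider the boxes which meet $a^6$, together with all the boxes used,
recursively, in sampling them. There are at most $C$ such boxes. Outside an
event of negligible probability, all $\nu_y$ in them are at most $p$. Their
spins are then flat, and the computation of Lemma \ref{flat} applies. It shows
that the joint density of their coordinates $v$ is $1+O^*(K^{-1/2})$ times the
normalized Gaussian density proportional to
\[
\prod_\square\exp\big(-K|1_\square\sA(v-Iw^a)|^2\big).
\]
The latter is a marginal of the Gaussian field with mean $Iw^a$ and covariance
$(2K\sA^*\sA)^{-1}$. By Lemma \ref{gauss}, the law of $v$ on $a^6$ is therefore
within $O^*(K^{-1/2})$, in total variation, of the law of $v^a+\zeta$ from the
definition of $\psi_a$. Under both laws the second moment of $\rho_0(a)$ is
$O^*(1)$. So
\begin{equation}
\E\big[\mathbb I_{\mathcal A}\,\rho_0(a)\big]=\psi_a(v^a)+O^*(K^{-1/4}).
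\label{TV}
\end{equation}

\subsection{The contraction: Proof of Proposition \ref{small}}

Since $K^{-1/4}\leq h^4$, the relations (\ref{first}), (\ref{counter}),
(\ref{TV}) and Lemma \ref{taylor} give
\[
|\rho_1(B)|\leq h^3R'(B)
+h^2\ell^{2d}\sum_{a\subset B}\big(K\Vert v^a\Vert^2\big)^{3/2}.
\]
As $v^a$ vanishes at $x_a$, we have
$\Vert v^a\Vert^2\leq C\ell^{2d}\sum_{x\in a^6}|\nabla Iw|_x^2$. By
(\ref{coer}), (\ref{I2}) and (\ref{ex}),
\[
\sum_{a\subset B}K\Vert v^a\Vert^2\lesssim\ell^{2d}E'_{B^5},\qquad
\max_{a\subset B}K\Vert v^a\Vert^2\lesssim\ell^{3d}b^{-2}E'_{B^5}.
\]
Recall that $\ell^{6d}\leq b^{3/10}$. We arrive at
\[
|\rho_1(B)|\leq h^3R'(B)+h^2b^{-1/2}\big(E'_{B^5}\big)^{3/2}.
\]
This proves the claim, because $(h')^2\geq h^2b^{-1/5}$ and $h\leq b^{-1}$.
$\blacksquare$

\section{Proof of the Main Theorem \ref{T}}

We first check that the iteration can be started.

\begin{lemma}
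\label{start} For large $\beta$ the weight $e^{-\beta H}$ is $K$-regular with
$K=\beta$, on every torus whose side is a multiple of $\ell^2$.
\end{lemma}

\begin{proof}
Let $U^{(2)}$ be the quadratic Taylor term of $U\circ\phi$ at $0$. It is
$G_o$-invariant and at least $c|\nabla v|_0^2$. It is non-negative and vanishes
on constants, so it depends only on differences. For large $K$ the form
$q=\av_{|x|\leq r}U_x^{(2)}$ is therefore admissible. Put
$\bar U_x=\av_{|x'-x|\leq r}U_{x'}$ and, for cells $B$ of side $\ell$,
\[
u_B=\sum_x\chi_B(x)\big(e_x-\beta\bar U_x\big),\qquad
\rho(X)=\prod_{B\in X}(e^{u_B}-1).
\]
Then (\ref{rep}) holds, and only (\ref{bound}) needs a proof.

Let $\cN$ be the set of $B\in X$ with
$K\sum_{x\in B^1}|\nabla\sigma|_x^2>\lambda\ell$. For the other cells Taylor's
formula gives $u_B=O^*(K^{-1/2})$, so $|e^{u_B}-1|\leq h^2$. Let $Z\subset\cN$
and put
\[
\cD=K\sum_{x\in\cN^1}|\nabla\sigma|_x^2,\qquad
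\Gamma=\beta\sum_{B\in Z}\sum_x\chi_B(x)\bar U_x+\tfrac12E_{\cN^2\setminus Z}.
\]
The Peierls condition and (\ref{ex}) give $\Gamma\gtrsim\cD$ and
$E_Z\lesssim\cD$, while $\cD\geq3^{-d}\lambda\ell|\cN|$. Hence
\[
\sum_{B\in Z}u_B=E_Z+\tfrac12E_{\cN^2\setminus Z}-\Gamma
\leq(1-\eps)E_{\cN^2}-2\lambda|\cN^2|.
\]
Summing over $Z$, we get
$|\rho(X)|\leq h^{2|X\setminus\cN|}\,2^{|\cN|}e^{-\lambda|\cN^2|}R(X)
\leq h^{2|X|}R(X)$.
\end{proof}

The only consequence of regularity that we need is a bound on the free energy.

\begin{lemma}
\label{pressure} If $W\geq0$ is $K$-regular on a torus with $|\mathbb T|$
sites, then
\[
\int W\,e^{(K/b)\Vert\nabla m\Vert^2}dm\leq K^{C|\mathbb T|}\int W\,dm.
\]
\end{lemma}

\begin{proof}
Take the constant in (\ref{rep}) to be $1$. By (\ref{bound}),
$W\leq K^{C|\mathbb T|}e^{-\eps\sum_xe_x}$. By (\ref{ex}),
$\eps\sum_xe_x\geq(K/b)\Vert\nabla m\Vert^2$. So the left side is at most
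$K^{C|\mathbb T|}$.

For a lower bound on $\int W$, restrict all the spins to the ball of radius
$1/K$ around $o$. This set has measure at least $K^{-C|\mathbb T|}$. On it
$e_x\leq1$ and $|\rho(X)|\leq(Ch)^{|X|}$. Put
$\Xi(S)=\sum_{X\subset S}\rho(X)$. For $B\notin S$,
\[
\Xi(S\cup\{B\})=\Xi(S)+\sum_X\rho(X)\,\Xi(S\setminus X^{10}),
\]
where $X$ runs over the connected subsets of $S\cup\{B\}$ containing $B$. There
are at most $C^j$ of them of size $j$. By the usual induction on $|S|$, we get
$\Xi(S\cup\{B\})\geq\frac12\Xi(S)>0$. So $W\geq(2e)^{-|\mathbb T|}$ on our set.
\end{proof}

We take $\gamma$ so small that also $5\gamma<1-\theta$. Put $K_0=\beta$ and
$K_{k+1}=K_k'$. Let $b_k$ be the corresponding block sizes, and
$L_k=b_0\cdots b_{k-1}$.

Let $\mu$ be a translation-invariant Gibbs state. Starting from
$m^{(0)}=\sigma$, generate the block spins $m^{(1)},m^{(2)},\ldots$ by the
kernels $\mathcal T$, and denote the joint law by $\mu$ again. The same
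construction on a torus gives $m^{(k)}$ a $K_k$-regular density, by Lemma
\ref{start} and Theorem \ref{RG}, provided the side $L$ is a large enough power
of $2$.

The interaction is bounded and of finite range. So the marginal of $\mu$ on a
cube of side $L$ has density at most $\exp(C_U\beta L^{d-1})$ with respect to
the Gibbs measure of the torus. Lemma \ref{pressure} and Jensen's inequality
give
\[
\frac{K_k}{b_k}\Big(\frac L{L_k}-2\Big)^d\mu\big(|\nabla m^{(k)}|_0^2\big)
\leq C\Big(\frac L{L_k}\Big)^d\ln K_k+C_U\beta L^{d-1}.
\]
Letting $L\to\infty$ with $k$ fixed, we get
$\mu(|\nabla m^{(k)}|_0^2)\leq b_k^2/K_k$. By (\ref{poinc}) and the definition
of $\mathcal T$,
\[
\av_{x\in[0]}\mu\big(|m_x^{(k)}-m_0^{(k+1)}|^2\big)
\leq\frac{Cb_k^4}{K_k}+\frac C{K_{k+1}}\leq K_k^{5\gamma-1}.
\]
The triangle inequality in $L^2$ now gives, for every $k$,
\[
\Big(\av_{x\in[0,L_k)^d}\mu\big(|\sigma_x-m_0^{(k)}|^2\big)\Big)^{1/2}
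\leq\sum_{j\geq0}K_j^{(5\gamma-1)/2}\leq\beta^{-\theta/2}.
\]
Let $\bar\sigma$ be the mean spin in $[0,L_k)^d$. Then
\[
1-|\bar\sigma|^2=\av_x|\sigma_x-\bar\sigma|^2\leq\av_x|\sigma_x-m_0^{(k)}|^2.
\]
The limit in Theorem \ref{T} exists by the mean ergodic theorem, so the first
claim is proved.

For ergodic $\mu$ this limit equals $|\mu(\sigma_0)|^2$. Moreover,
\[
\mathrm{dist}(\mu(\sigma_0),M)^2\leq\mu\big(|\sigma_0-\mu(\sigma_0)|^2\big)
\leq\beta^{-\theta},
\]
so the nearest point of $M$ is unique. Ergodic Gibbs states exist \cite{Ge}.
The group $G$ acts on them, and moves this nearest point transitively over $M$.
$\blacksquare$\medskip

\begin{proof}[Proof of Corollary \ref{C}]
We verify the Peierls condition. Up to a constant, the pair Hamiltonian is
$\frac12\sum J(x-y)|\sigma_x-\sigma_y|^2$. Write each difference as a sum of
nearest-neighbor differences. The Hamiltonian becomes
$\langle\nabla\sigma,\mathsf B\nabla\sigma\rangle$, where $\nabla$ is the forward
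gradient and $\mathsf B$ is a symmetric finite-range convolution with values in
$d\times d$ matrices.

Let $\mathbf d(k)=(e^{ik_j}-1)_j$. By assumption
$\mathbf d^*\hat{\mathsf B}\mathbf d\geq c|k|^2$, and
$\hat{\mathsf B}(0)=\frac12\sum_xJ(x)xx^{t}$ is positive definite. Adding
$s(|\mathbf d|^2-\mathbf d\mathbf d^*)$ to $\hat{\mathsf B}$ does not change the
Hamiltonian. By compactness, for large $s$ it makes $\mathsf B\geq2c_1$ for some
$c_1>0$.

Next we use Fej\'er averaging, as in \cite{Dr}. Divide the kernel of
$\mathsf B-c_1$ at $x$ by $\prod_j(1-|x_j|/L)$. For large $L$ the resulting
operator $\mathsf B_L$ is still positive. With $\Lambda=[0,L)^d$, the translates
of
\[
U=\frac{c_1}2|\nabla\sigma|_0^2
+L^{-d}\big\langle1_\Lambda\nabla\sigma,\mathsf B_L1_\Lambda\nabla\sigma
\big\rangle
\]
add up to the pair Hamiltonian, so it satisfies the Peierls condition.

Finally, $V$ takes one value on all constant configurations, and by (\ref{L})
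its differential vanishes there. After subtracting this value we have
$|V|\leq C_V\sum_{|x|\leq r_0}|\nabla\sigma|_x^2$ for some $r_0$. So
$\av_{|x|\leq r_0}U_x+\kappa V$ has the required properties when $|\kappa|$ is
small.
\end{proof}

\section{Conclusions}

We have shown that in dimension $d\geq3$, under the condition (\ref{L}), the
breaking of a compact continuous symmetry follows from the stability of the
constant ground states alone. In particular, it persists under all small
symmetric, translation-invariant, finite-range perturbations of the
interaction.

We have not classified the ergodic states, nor found the decay of their
correlations. Translation invariance enters through Lemma \ref{gauss}, so
disordered couplings are not covered either. A natural next step is to combine
Theorem \ref{RG} with contour methods, in order to treat phase diagrams and
interfaces, such as those of \cite{SV}, in which one of the phases has
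Goldstone modes.

\begin{thebibliography}{9999}

\bibitem[B1]{B1}T. Balaban: A low temperature expansion for classical
$N$-vector models. I. A renormalization group flow. Comm. Math. Phys. 167,
103--154, 1995.

\bibitem[B2]{B2}T. Balaban: The large field renormalization operation for
classical $N$-vector models. Comm. Math. Phys. 198, 493--534, 1998.

\bibitem[BO]{BO}T. Balaban, M. O'Carroll: Low temperature properties for
correlation functions in classical $N$-vector spin models. Comm. Math. Phys.
199, 493--520, 1999.

\bibitem[Br]{Br}D. Brydges: Lectures on the renormalisation group. In:
Statistical Mechanics, IAS/Park City Math. Ser. 16, AMS, 2009.

\bibitem[BY]{BY}D. Brydges, H.-T. Yau: Grad $\phi$ perturbations of massless
Gaussian fields. Comm. Math. Phys. 129, 351--392, 1990.

\bibitem[CT]{CT}J.-M. Combes, L. Thomas: Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators. Comm. Math. Phys. 34,
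251--270, 1973.

\bibitem[DG]{DG}P. Dario, C. Garban: Phase transitions for the $XY$ model in
non-uniformly elliptic and Poisson--Voronoi environments. arXiv:2311.16546.

\bibitem[Dr]{Dr}M. Dritschel: On factorization of trigonometric polynomials.
Integral Equations Operator Theory 49, 11--42, 2004.

\bibitem[FILS]{FILS}J. Fr\"ohlich, R. Israel, E. Lieb, B. Simon: Phase
transitions and reflection positivity I. Comm. Math. Phys. 62, 1--34, 1978.

\bibitem[FSS]{FSS}J. Fr\"ohlich, B. Simon, T. Spencer: Infrared bounds, phase
transitions and continuous symmetry breaking. Comm. Math. Phys. 50, 79--95,
1976.

\bibitem[FS]{FS}J. Fr\"ohlich, T. Spencer: Massless phases and symmetry
restoration in abelian gauge theories and spin systems. Comm. Math. Phys. 83,
411--454, 1982.

\bibitem[GS]{GS}C. Garban, T. Spencer: Continuous symmetry breaking along the
Nishimori line. J. Math. Phys. 63, 093302, 2022.

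\bibitem[GK]{GK}K. Gaw\c{e}dzki, A. Kupiainen: Block spin renormalization group
for dipole gas and $(\nabla\phi)^4$. Ann. Physics 147, 198--243, 1983.

\bibitem[Ge]{Ge}H.-O. Georgii: Gibbs Measures and Phase Transitions. De
Gruyter, 1988.

\bibitem[Ha]{Ha}X. Han: Infrared bound for the $O(N)$ model with Villain-type
interaction on the torus of dimension $d\geq3$. arXiv:2611.41598.

\bibitem[KK]{KK}T. Kennedy, C. King: Spontaneous symmetry breakdown in the
abelian Higgs model. Comm. Math. Phys. 104, 327--347, 1986.

\bibitem[OP]{OP}E. Olivieri, P. Picco: Cluster expansion for $d$-dimensional
lattice systems and finite-volume factorization properties. J. Stat. Phys. 59,
221--256, 1990.

\bibitem[O]{OAI}OpenAI: Spontaneous magnetization in the quantum Heisenberg
ferromagnet; and Bloch's law for finite-range Heisenberg ferromagnets in three
dimensions. Preprints, github.com/openai/math, 2026.

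\bibitem[PS]{PS}S. Pirogov, Ya. Sinai: Phase diagrams of classical lattice
systems. Theor. Math. Phys. 25, 1185--1192, 1975.

\bibitem[SV]{SV}S. Shlosman, Y. Vignaud: Dobrushin interfaces via reflection
positivity. arXiv:math-ph/0610060.

\end{thebibliography}
\end{document}
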